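\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\NA}{\mathrm{NA}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\inn}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

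\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{conj}{\bf{Conjecture}}
\newtheorem*{thmA}{\bf{Theorem A}}
\newtheorem*{thmB}{\bf{Theorem B}}
\newtheorem*{corC}{\bf{Corollary C}}
\newtheorem*{thmD}{\bf{Theorem D}}

\title[Equivariant test configurations and K-polystability]{Equivariant test configurations do not detect K-polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Codogni and Stoppa conjectured that K-polystability of a polarized variety can be tested on the configurations which are equivariant for a given reductive group, as it can for Fano varieties. We disprove the conjecture by a smooth fourfold, both for the connected automorphism group, which is a torus, and for a finite group. It follows that K-stability is preserved neither by finite \'etale covers nor by extension of the ground field. In the other direction, we prove the conjecture for the big torus of every polarized toric variety.
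\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A normal polarized complex variety $(X,L)$ is K-polystable if the Donaldson--Futaki invariant $\DF(\cX,\cL)$ of every normal test configuration is non-negative and vanishes only for products. It is K-stable if the invariant vanishes only for trivial configurations. When $(X,L)$ has symmetries, one would like to test only the degenerations which respect them. The relative K-stability of \cite{Sze07} and the reduced norm of \cite{His16} are defined for equivariant configurations alone. The same is true of the combinatorial criteria which begin with Donaldson's work on toric varieties \cite{Don02}.

For a subgroup $G\subseteq\Aut(X,L)$, we say that $(X,L)$ is \emph{$G$-equivariantly K-polystable} if the above condition holds for the $G$-equivariant normal test configurations. The following conjecture says that nothing is lost by this restriction.

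\begin{conj}[{\cite[Conjecture 1]{CS19}}]
If $G$ is reductive, then $G$-equivariant K-polystability implies K-polystability.
\end{conj}

For the anticanonical polarization this is a theorem. It was proved for Fano manifolds in \cite{DSz16}. For singular Fano varieties it was proved in \cite{LWX21} for tori, in \cite{LZ22} for finite groups, and in \cite{Zhu21} for all reductive groups, together with invariance under field extensions. For a general polarization and a torus $G$, Codogni and Stoppa specialize a test configuration to an equivariant filtration with no larger invariant. The difficulty is that this filtration need not be finitely generated.

The uniform analogue is also known. Hisamoto \cite{His16} proposed to bound $\DF$ from below by the reduced norm, on configurations equivariant for $G=\Aut^0(X,L)$. For smooth $X$ and reductive $G$, Trusiani \cite{Tru26}, building on \cite{Li22}, showed that $G$-uniform K-stability is equivalent to the existence of a constant scalar curvature K\"ahler metric. Such a metric implies K-polystability \cite{BDL20}. This route is closed for the non-uniform notion, because Liu \cite{Liu26} found a K-polystable fivefold without such a metric. Liu verified the conjecture for that fivefold. We show that it is false in general.

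\begin{thmA}
There is a smooth polarized fourfold $(X,L)$ such that $G=\Aut^0(X,L)$ is a torus and the following hold.
\begin{itemize}
\item[$(i)$] $(X,L)$ is K-semistable and $G$-equivariantly K-polystable.
\item[$(ii)$] $(X,L)$ has a test configuration with $\DF=0$ whose central fiber is smooth and not isomorphic to $X$. In particular $(X,L)$ is not K-polystable.
\end{itemize}
\end{thmA}

Thus K-polystability relative to a maximal torus, together with the vanishing of the Futaki character, does not imply K-polystability. The same fourfold violates the conjecture for a finite group.

\begin{thmB}
The group $\Gamma=(\Z/2\Z)^2$ acts on $(X,L^{\otimes2})$, freely on $X$, in such a way that every non-trivial $\Gamma$-equivariant normal test configuration has $\DF>0$.
\end{thmB}

\begin{corC}
\
\begin{itemize}
\item[$(i)$] There is a K-stable polarized manifold with a finite \'etale cover which is not K-polystable.
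\item[$(ii)$] There is a smooth polarized variety over $\R$ which is K-stable for test configurations defined over $\R$, but whose complexification is not K-polystable.
\end{itemize}
\end{corC}

The tools developed for these results also give a positive theorem. It says that Donaldson's condition on piecewise linear functions is K-polystability in the full sense, in every dimension.

\begin{thmD}
Let $(X,L)$ be a normal polarized toric variety with big torus $T$ and polytope $Q$. The following are equivalent.
\begin{itemize}
\item[$(i)$] $(X,L)$ is K-polystable.
\item[$(ii)$] $(X,L)$ is $T$-equivariantly K-polystable.
\item[$(iii)$] For every rational piecewise linear concave function $g$ on $Q$,
\begin{equation*}
\cD(g):=\bar S\int_Q g-\int_{\partial Q}g\,d\sigma\geq0,
\end{equation*}
with equality if and only if $g$ is affine.
\end{itemize}
Here $d\sigma$ is the lattice measure on the facets and $\bar S=\sigma(\partial Q)/\vol(Q)$.
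\end{thmD}

Let us describe the example. It is a $\P^2$-bundle over $C\times\P^1$, where $C$ is an elliptic curve, and it is attached to an extension class $e$ which can be viewed as a matrix of binary quartics. The numerical data are chosen so that degenerations of $e$ by one-parameter subgroups have $\DF=0$. However, $L$ is ample only as long as $e$ has no zero on $\P^1$. Over a zero there appears an elliptic curve on which $L$ has degree zero and infinite order, and finite generation fails as in Zariski's example \cite{Zar62}. Our class $e$ has a zero-free degeneration, but no equivariant one.

The main work is to exclude all other test configurations. We specialize their filtrations as in \cite{CS19} and \cite{Sze15}, and estimate the total weight to second order by the concave transform of \cite{BC11} and \cite{WN12}. The positivity comes from a polynomial which is the extremal polynomial of \cite{ACGT08} for a degenerate class. Specializations with affine concave transform were also used in \cite{Liu26}, where the comparison with a product is made by another method. Our way back from the specialization is in Section~\ref{rigid}. The $L^2$-pairing between a filtration and a vector field, which underlies the projection in \cite{His16}, selects a direction in which the specialization can be undone on a subalgebra of full volume. Such a subalgebra determines the variety. The proofs are algebraic and do not use the existence of any canonical metric.

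\section{Preliminary materials}

\subsection{Test configurations and filtrations}\label{filt}

We follow \cite{BHJ17}. Test configurations $(\cX,\cL)$ are relatively ample, and $\cL$ is a $\Q$-line bundle. The letter $m$ always runs over the multiples of a sufficiently divisible integer $r$. We put $R_m=H^0(X,mL)$, $R=\bigoplus R_m$ and $N_m=\dim R_m$.

A \emph{filtration} is a decreasing multiplicative family of subspaces $\cF^\lambda R_m$, $\lambda\in\Z$, such that the weight $\lambda(s):=\max\{\lambda: s\in\cF^\lambda R_m\}$ satisfies $\abs{\lambda(s)}\leq Cm$ for $s\neq0$. Its \emph{jumping numbers} on $R_m$ are the integers $\lambda$, each counted $\dim\cF^\lambda R_m/\cF^{\lambda+1}R_m$ times. Let $w(m)$ be their sum. If $N_m=a_0m^n+a_1m^{n-1}+o(m^{n-1})$ and $w(m)=b_0m^{n+1}+b_1m^n+o(m^n)$, we set
\begin{equation}\label{DF}
\DF(\cF):=\frac{2}{a_0}\Big(\frac{a_1}{a_0}b_0-b_1\Big).
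\end{equation}

A test configuration determines a filtration with finitely generated Rees algebra $\bigoplus\tau^{-\lambda}\cF^\lambda R_m$, and \eqref{DF} is its Donaldson--Futaki invariant. If the configuration is $G$-equivariant, the subspaces $\cF^\lambda R_m$ are $G$-stable. A normal test configuration is trivial if and only if the distribution of the jumping numbers divided by $m$ tends to a Dirac mass \cite[Corollary B]{BHJ17}.

Suppose that a torus acts, so that $R=\bigoplus R_{m,u}$. We call $\cF$ \emph{graded} if it is the direct sum of its restrictions to the $R_{m,u}$. We may then \emph{twist} $\cF$ by adding an integral linear function of $(m,u)$ to the weights. For an equivariant test configuration this only changes the $\C^*$-action by a one-parameter subgroup of the torus and by a scalar character.

A \emph{degree} on $R$ is an increasing multiplicative filtration $R_{m,\leq k}$, indexed by an ordered abelian group. Let $R'=\bigoplus R'_{m,k}$ be the associated graded ring, and let $\bar s\in R'$ be the leading form of $s$. The \emph{specialization} of $\cF$ is the graded filtration of $R'$ whose step $\lambda$ on $R'_{m,k}$ is the image of $\cF^\lambda R_m\cap R_{m,\leq k}$. It has the same jumping numbers as $\cF$, hence the same $\DF$, and $\lambda(s)\leq\lambda(\bar s)$.

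\subsection{Concave transform}

Let $Q\subset\R^d$ be a $d$-dimensional lattice polytope. Let $\Sigma$ be a semigroup of pairs $(m,a)$ with $a\in mQ\cap\Z^d$, containing every pair for which $a$ is interior to $mQ$. Let $J\colon\Sigma\to\Z$ be superadditive with $\abs{J(m,a)}\leq Cm$. Its concave transform is
\begin{equation*}
\Phi(z):=\limsup_{m\to\infty,\ a/m\to z}\frac{J(m,a)}{m},\qquad z\in Q.
\end{equation*}
The first lemma is a special case of the results in \cite{BC11} and \cite{WN12}.

\begin{lem}\label{transform}
The function $\Phi$ is continuous and concave. We have $J(m,a)\leq m\Phi(a/m)$ and $\sum_aJ(m,a)=m^{d+1}\int_Q\Phi+o(m^{d+1})$.
\end{lem}

\begin{proof}
The function is bounded and upper semicontinuous. Superadditivity gives the concavity and the inequality. A concave function on a polytope is lower semicontinuous \cite{GKR68}, so $\Phi$ is continuous.

Let $z$ be an interior point and $\e>0$ small. Choose $(m',a')\in\Sigma$ with $\abs{a'/m'-z}<\e^2$ and $J(m',a')\geq m'(\Phi(z)-\e)$. If $m\to\infty$ and $a/m\to z$, then
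\begin{equation*}
(m,a)-\lfloor(1-\e)m/m'\rfloor(m',a')
\end{equation*}
eventually lies in $\Sigma$, and its first coordinate is $\e m+O(1)$. Hence $\liminf J(m,a)/m\geq\Phi(z)-O(\e)$. So the upper limit defining $\Phi(z)$ is a limit, and dominated convergence gives the last assertion.
\end{proof}

\begin{lem}\label{integral}
Assume that $\Phi$ is Lipschitz and that $\sum_a\big(m\Phi(a/m)-J(m,a)\big)=o(m^d)$. Then $\Phi$ is the minimum of finitely many functions $\alpha+\inn{\beta,z}$ with $r\alpha\in\Z$ and $\beta\in\Z^d$. Moreover $J(m,a)=m\Phi(a/m)$ for all but $o(m^d)$ points $a$.
\end{lem}

\begin{proof}
Put $\e(m,a)=m\Phi(a/m)-J(m,a)\geq0$ and let $v$ be a coordinate vector. The functions $z\mapsto\e(m,\lfloor mz\rfloor)$ and $z\mapsto\e(m,\lfloor mz\rfloor+v)$ tend to zero in $L^1_{\rm loc}$ of the interior, hence almost everywhere along a subsequence. Since $J$ is integer valued, $\partial_v\Phi\in\Z$ almost everywhere. As $\Phi$ is Lipschitz and concave, it is the minimum of finitely many affine functions with integral slopes.

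On an open set where $\Phi=\alpha+\inn{\beta,z}$ we have $\e(m,a)\geq\dist(m\alpha,\Z)$. So $\dist(m\alpha,\Z)\to0$ along the multiples of $r$, which forces $r\alpha\in\Z$. The numbers $\e(m,a)$ are therefore non-negative integers, and their sum is $o(m^d)$.
\end{proof}

\begin{lem}\label{EM}
Let $\rho\geq0$ be affine and let $g$ be continuous and concave on $Q$. Then
\begin{equation*}
\sum_{a\in mQ\cap\Z^d}(\rho g)(a/m)\leq m^d\int_Q\rho g+\frac{m^{d-1}}2\int_{\partial Q}\rho g\,d\sigma+o(m^{d-1}).
\end{equation*}
Equality holds if $g$ is affine.
\end{lem}

\begin{proof}
Put $E_m(h)=\sum h(a/m)-m^d\int_Qh$. For a polynomial $h$, the Euler--Maclaurin formula \cite{Tat11} gives $E_m(h)=\frac12m^{d-1}\int_{\partial Q}h\,d\sigma+O(m^{d-2})$. This proves the last assertion.

For each cube of the grid $m^{-1}\Z^d$ contained in $Q$, subtract the mean of $h$ over the cube from its mean over the vertices. Let $I_m(h)$ be the sum of these differences. Then
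\begin{equation*}
\abs{E_m(h)-I_m(h)}\leq Cm^{d-1}\sup\abs{h},
\end{equation*}
and $I_m(h)=O(m^{d-2})$ for a polynomial. The difference is zero for affine functions and non-positive for concave ones. On a cube with center $c$, the function $\rho g$ is the sum of the concave function $\rho(c)g$, an affine function, and $(\rho-\rho(c))(g-g(c))$. The last term is uniformly $o(1/m)$. Hence $I_m(\rho g)\leq o(m^{d-1})$. We conclude by approximating $\rho g$ uniformly by polynomials in the expression $E_m-I_m$.
\end{proof}

\section{Undoing a specialization}\label{rigid}

\subsection{Subalgebras of full volume}

We use the following fact \cite[Theorem A]{FKL16}. If $L$ is nef and big on a smooth projective variety and $D\neq0$ is an effective $\R$-divisor, then $\vol(L-D)<\vol(L)$.

\begin{prop}\label{full}
Let $L$ and $L'$ be nef and big $\Q$-line bundles on normal projective varieties $Y$ and $Y'$, with section rings $R$ and $R'$. Let $S\subseteq R$ be a graded subalgebra and let $\iota\colon S\to R'$ be an injective graded homomorphism. Assume that $\dim S_m/\dim R_m$ and $\dim S_m/\dim R'_m$ tend to $1$.

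Then $\iota$ induces an isomorphism of function fields. If $p\colon Z\to Y$ and $q\colon Z\to Y'$ resolve the corresponding birational map, with $Z$ smooth and projective, then
\begin{equation*}
p^*\dv s=q^*\dv\iota(s)\qquad\text{for all }0\neq s\in S_m.
\end{equation*}
If $L$ and $L'$ are ample, $q\circ p^{-1}$ is an isomorphism.
\end{prop}

\begin{proof}
The quotients of elements of $S$ of equal degree form a field. Suppose that $f,g\in R_{m_0}$ and that $f/g$ is not in this field. Then $fS_m\cap gS_m=0$, so $2\dim S_m\leq\dim R_{m+m_0}$. This is false for large $m$. The field is therefore $\C(Y)$. The same argument applies to $\iota(S)$.

It follows that the $\Q$-divisor $D=m^{-1}(p^*\dv s-q^*\dv\iota(s))$ does not depend on $m$ or $s$. Suppose that it has a coefficient $c>0$ along a prime divisor $D_0$. Then every element of $S_m$ vanishes to order at least $cm$ along $D_0$, so $\vol(p^*L-cD_0)\geq\vol(p^*L)$. This is impossible. By symmetry $D=0$.

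In particular $p^*L\equiv q^*L'$. In the ample case $p$ and $q$ contract the same curves, and the last assertion follows.
\end{proof}

\begin{dfn}
Let $R$ carry a $\Z$-valued degree with associated graded ring $R'$. A filtration $\cF$ of $R$ is \emph{opposite} to this degree if there is $\alpha\in r^{-1}\Z$ with the following property. All jumping numbers of the specialization on $R'_{m,k}$ are at most $\alpha m+k$, and equality holds for all but $o(N_m)$ of the jumping numbers on $R'_m$.
\end{dfn}

\begin{lem}\label{opposite}
Suppose that $\cF$ is opposite to a degree, and put
\begin{equation*}
S_{m,k}=\cF^{\alpha m+k}R_m\cap R_{m,\leq k}.
\end{equation*}
The sum $S$ of these spaces is direct and is a subalgebra. The leading forms define an injective homomorphism $\iota\colon S\to R'$, and $\dim S_m=(1-o(1))N_m$.
\end{lem}

\begin{proof}
For $0\neq s\in S_{m,k}$ we have $\alpha m+k\leq\lambda(s)\leq\lambda(\bar s)\leq\alpha m+\deg s$. So $s$ has degree exactly $k$. Hence the sum is direct, and $S_{m,k}$ maps isomorphically onto the step $\alpha m+k$ of the specialization on $R'_{m,k}$. The dimension of this step is the number of jumping numbers equal to $\alpha m+k$. Multiplicativity is clear.
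\end{proof}

\subsection{Choice of the direction}

Let $R=\bigoplus R_{m,u}$ be graded by $u\in\Z^d$. We assume that the distribution of $u/m$, counted with multiplicity $\dim R_{m,u}$, converges to a measure $\mu$ which has a density on a polytope.

\begin{dfn}
A graded filtration is \emph{almost linear} if there is a function $\ell(m,u)=\alpha m+\inn{\beta,u}$, with $r\alpha\in\Z$ and $\beta\in\Z^d$, such that all jumping numbers on $R_{m,u}$ are at most $\ell(m,u)$, and equality holds for all but $o(N_m)$ of the jumping numbers on $R_m$.
\end{dfn}

A monomial order, that is, a total order on $\Z^d$ compatible with addition, defines a degree on $R$ whose associated graded ring is $R$ again. So it specializes every filtration to a graded one.

\begin{prop}\label{direction}
Suppose that the specialization of $\cF$ is almost linear for every monomial order. Let $\ell_0=\alpha m+\inn{\beta,u}$ be the function obtained from one of them. Then every order refining the degree $k(u)=\inn{\beta,u}$ gives the same function $\ell_0$. In particular $\cF$ is opposite to the degree $k$.
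\end{prop}

\begin{proof}
Fix a monomial order. For a subspace $V\subseteq R_m$, let $V_u\subseteq R_{m,u}$ be the space of leading forms of exponent $u$. Then $\sum_u\dim V_u=\dim V$, and for every $c$
\begin{equation*}
\dim(V\cap R_{m,\leq c})\leq\sum_{k(u)\leq c}\dim V_u,
\end{equation*}
where $R_{m,\leq c}$ refers to the degree $k$. Equality holds if the order refines $k$. Consequently $\sum_uk(u)\dim V_u$ is largest for an order refining $k$.

Apply this to all $V=\cF^\lambda R_m$ and sum over $\lambda$. We find that the sum of the products $\lambda\cdot\ell_0(m,u)$, over all $u$ and all jumping numbers $\lambda$ of the specialization on $R_{m,u}$, is largest for an order refining $k$. Let $\ell$ be the linear function given by such an order. Dividing by $m^2N_m$ and passing to the limit, we get
\begin{equation*}
\int\ell\,\ell_0\,d\mu\geq\int\ell_0^2\,d\mu,
\end{equation*}
where the functions are evaluated at $m=1$. Both specializations have the jumping numbers of $\cF$, so $\int\ell^2d\mu=\int\ell_0^2d\mu$. Therefore $\int(\ell-\ell_0)^2d\mu\leq0$ and $\ell=\ell_0$.
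\end{proof}

\section{The counterexample}

\subsection{A family of fourfolds}

Fix an elliptic curve $C$, a line bundle $M$ of degree two on $C$, and a \emph{non-torsion} line bundle $P$ of degree zero. Let $B=C\times\P^1$, with coordinates $(x:y)$ on $\P^1$, and put $\cN=M^{-1}\boxtimes\cO(4)$. Then
\begin{equation*}
H^1(B,\cN)=H^1(C,M^{-1})\otimes H^0(\P^1,\cO(4)),\qquad h^1(C,M^{-1})=2.
\end{equation*}
A pair $e=(e_1,e_2)$ of such classes defines an extension
\begin{equation*}
0\to\cN\to\cE_e\to\cO^{\oplus2}\to0.
\end{equation*}
A \emph{zero} of $e$ is a point $b\in\P^1$ such that the extension splits on $C\times\{b\}$. Let $\pi\colon X_e=\P(\cE_e)\to B$ be the bundle of one-dimensional quotients, and put
\begin{equation*}
L=\cO_{X_e}(5)\otimes\pi^*\big((M^{5}\otimes P)\boxtimes\cO(1)\big).
\end{equation*}
Let $A$ and $H$ be the pull-backs to $X_e$ of a point of $C$ and of a point of $\P^1$. Let $E=\P(\cO^{\oplus2})=C\times\P^1\times\P^1$ be the divisor cut out by $\cN\to\cE_e$. We have $L\equiv5E+21H$, and $L|_E$ is ample.

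\begin{lem}\label{ample}
The bundle $L$ is nef and $L+A$ is ample. The irreducible curves on which $L$ has degree zero are in bijection with the zeros of $e$. If $e$ has no zero, $L$ is ample.
\end{lem}

\begin{proof}
The bundle $\cE_e\otimes M$ is an extension of nef bundles. It becomes an extension of ample ones after the $\Q$-twist by $(A+H)/5$. This gives the first assertion.

An irreducible curve has $L$-degree zero if and only if it is disjoint from $E$ and lies over a point $b\in\P^1$. The complement $X_e\setminus E$ is the affine bundle of splittings of the extension. A complete curve in it over $b$ is a multisection over $C\times\{b\}$, and its barycenter is a section. So $b$ is a zero. Conversely, over a zero the affine bundle is the total space of $M^{-1}\oplus M^{-1}$, which contains exactly one complete curve.

Assume that $e$ has no zero. We apply the Nakai--Moishezon criterion. A subvariety which meets $E$ has positive degree, since $L\equiv5E+21H$ and $L|_E$ is ample. A subvariety disjoint from $E$ is finite over $B$. It cannot dominate $B$, for it would then contain a curve of degree zero. So it has dimension at most one, and we have already treated curves.
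\end{proof}

Let $R(e)$ be the section ring of $(X_e,L)$. Over an affine open subset of $C$ the extension splits. We then have fiber coordinates $z_0,z_1,z_2$, where $z_0$ is the equation of $E$. A change of splitting replaces $z_k$ by $z_k+e_kz_0$ for $k=1,2$, where $e_k$ now stands for a cocycle. Locally on $C$, a section of $mL$ is a sum of terms
\begin{equation}\label{monomial}
c_u\,z_0^{5m-j}z_1^{j_1}z_2^{j_2}\,x^{21m-4j-i}y^i,\qquad j:=j_1+j_2.
\end{equation}
Here $c_u$ is a section of $M^j\otimes P^m$, and $u=(j_1,j_2,i)$ is a lattice point of $m\Delta$, where
\begin{equation*}
\Delta=\{j_1,j_2\geq0,\ \ j\leq5,\ \ 0\leq i\leq21-4j\}\subset\R^3.
\end{equation*}

For $e=0$ the coordinates are global and $R(0)=\bigoplus R_{m,u}$, with $R_{m,u}=H^0(C,M^j\otimes P^m)$. Since $P$ is non-torsion, for $m>0$ and \emph{every} $j\geq0$ we have
\begin{equation}\label{RR}
\dim R_{m,u}=2j,\qquad H^1(C,M^j\otimes P^m)=0.
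\end{equation}
In particular there are no sections with $j=0$.

The degrees in $z_1$, in $z_2$, and in $(z_1,z_2)$ are well defined on $R(e)$. By the vanishing in \eqref{RR}, the associated graded rings are as follows:
\begin{equation}\label{gr}
R(e)\ \overset{j_2}{\rightsquigarrow}\ R(e_1,0)\ \overset{j_1}{\rightsquigarrow}\ R(0),\qquad\qquad R(e)\ \overset{j}{\rightsquigarrow}\ R(0).
\end{equation}
We have $\int_\Delta j=250$ and $\int_{\partial\Delta}j\,d\sigma=300$, by \eqref{slices} below. Hence, for every $e$,
\begin{equation*}
N_m=500m^4+300m^3+o(m^3).
\end{equation*}
In particular $L$ is big.

\begin{lem}\label{zeros}
Suppose that a $\Z$-valued degree on $R(e)$ has associated graded ring $R(e')$, and that some filtration is opposite to it. Let $S$ and $\iota$ be as in Lemma \ref{opposite}. Then there is an isomorphism $\psi\colon X_e\to X_{e'}$ with $\psi^*\dv\iota(s)=\dv s$ for all $0\neq s\in S_m$. In particular $e$ and $e'$ have the same number of zeros.
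\end{lem}

\begin{proof}
Proposition \ref{full} gives a common resolution with $p^*L\equiv q^*L$. The projections of $X_e$ and $X_{e'}$ to $C$ are their Albanese maps, so $p^*A\equiv q^*A$. Since $L+A$ is ample on both varieties, $p$ and $q$ contract the same curves, and $\psi=q\circ p^{-1}$ is an isomorphism. It preserves the numerical class of $L$, so Lemma \ref{ample} gives the last assertion.
\end{proof}

\subsection{Lower bound of the Donaldson--Futaki invariant}

For a continuous concave function $g$ on $\Delta$ we put
\begin{equation*}
\cD_j(g)=\frac65\int_\Delta jg-\int_{\partial\Delta}jg\,d\sigma.
\end{equation*}

\begin{lem}\label{polytope}
We have $\cD_j(g)\geq0$, with equality if and only if $g$ is affine.
\end{lem}

\begin{proof}
The slice $\{j=t\}$ of $\Delta$ is the rectangle $0\leq j_2\leq t$, $0\leq i\leq21-4t$. Let $g_0(t)$ be the mean of $g$ over this rectangle. Let $g_1(t)$ be its mean over the two sides on which $j_2$ is extremal, and $g_2(t)$ its mean over the other two sides. Concavity gives $g_1,g_2\leq g_0$. We have
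\begin{equation}\label{slices}
\begin{split}
\int_\Delta jg&=\int_0^5t^2(21-4t)g_0\,dt,\\
\int_{\partial\Delta}jg\,d\sigma&=25g_0(5)+2\int_0^5\big(t(21-4t)g_1+t^2g_2\big)dt.
\end{split}
\end{equation}
Put
\begin{equation*}
\tilde g(t,\theta,\vartheta)=g\big((1-\theta)t,\ \theta t,\ \vartheta(21-4t)\big),\qquad 0\leq\theta,\vartheta\leq1.
\end{equation*}
This function is concave in each variable separately. So $g_0=\iint\tilde g\,d\theta\,d\vartheta$ is concave.

Consider the polynomial
\begin{equation*}
\Theta(t)=\frac1{25}\,t^3(5-t)(35-6t),
\end{equation*}
which is positive on $(0,5)$. It satisfies $\Theta(0)=\Theta'(0)=\Theta(5)=0$, $\Theta'(5)=-25$ and
\begin{equation*}
\Theta''=42t-6t^2-\frac65t^2(21-4t).
\end{equation*}
Integrating by parts twice, we obtain
\begin{equation*}
\cD_j(g)=\int_0^5\Theta\,(-g_0'')+2\int_0^5\big(t(21-4t)(g_0-g_1)+t^2(g_0-g_2)\big)dt,
\end{equation*}
where $-g_0''$ is a positive measure. Hence $\cD_j(g)\geq0$, with equality for affine $g$.

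If equality holds, then $g_1=g_2=g_0$ and $g_0$ is affine. So $\tilde g$ is affine in each variable separately, and it is a polynomial. Thus $g$ is smooth in the interior of $\Delta$, and it is affine along three independent directions through each point. Its Hessian is semidefinite, so it vanishes.
\end{proof}

\begin{prop}\label{bound}
Let $\cG$ be a $\Z^3$-graded filtration of $R(0)$ for which \eqref{DF} is defined. Then $\DF(\cG)\geq0$, and equality holds if and only if $\cG$ is almost linear with $\sum\big(\ell(m,u)-\lambda\big)=o(m^4)$, the sum being over all jumping numbers on $R(0)_m$.
\end{prop}

\begin{proof}
For $0\leq l<2j$, let $J(m,u,l)$ be the largest $\lambda$ such that $\dim\cG^\lambda R_{m,u}>l$. These are the jumping numbers on $R_{m,u}$, in decreasing order. Non-zero spaces of sections on a curve satisfy $\dim VV'\geq\dim V+\dim V'-1$. Hence $J$ is superadditive. Let $\Phi(u,l)$ be its concave transform on the polytope $\{u\in\Delta,\ 0\leq l\leq2j\}$. It is non-increasing in $l$.

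We first improve the inequality of Lemma \ref{transform}, using that $C$ has genus one:
\begin{equation}\label{shift}
J(m,u,l)\leq m\Phi\Big(\frac um,\frac{l+1}m\Big)\qquad\text{for }l\geq1.
\end{equation}
Put $\lambda=J(m,u,l)$ and $V=\cG^\lambda R_{m,u}$. After removing its base points, $V$ is a free linear system of dimension at least $l+1\geq2$ in some line bundle $M'$. Then $\deg M'=h^0(M')\geq l+1$. Choose $R_{m_0,u_0}=H^0(C,M'')$ with $\deg M''>\deg M'$. By the base point free pencil trick, $V^k\cdot R_{m_0,u_0}$ is all of $H^0(C,M'^k\otimes M'')$, multiplied by the equation of the base points. Its dimension exceeds $k(l+1)$. Therefore
\begin{equation*}
J\big(km+m_0,\ ku+u_0,\ k(l+1)\big)\geq k\lambda-Cm_0,
\end{equation*}
and \eqref{shift} follows as $k\to\infty$.

Define continuous functions on $\Delta$ by
\begin{equation*}
g(u)=\int_0^1\Phi(u,2j\theta)\,d\theta,\qquad\delta(u)=\Phi(u,0)-\Phi(u,2j)\geq0.
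\end{equation*}
The function $g$ is concave. Fix $(m,u)$ with $j>0$ and put $h(l)=m\Phi(u/m,l/m)$. By \eqref{shift} and the trapezoid inequality for the concave function $h$,
\begin{align*}
\sum_{l=0}^{2j-1}J(m,u,l)&\leq h(0)+\sum_{l=2}^{2j}h(l)\\
&\leq\int_0^{2j}h-\frac{h(0)-h(2j)}2+\big(h(0)-h(1)\big)\\
&=2jm\,g(u/m)-\frac m2\,\delta(u/m)+o(m).
\end{align*}
The error is uniform in $u$, because $\Phi$ is uniformly continuous. Summing over $u$ by Lemma \ref{EM}, we get
\begin{equation*}
w(m)\leq2m^5\int_\Delta jg+m^4\Big(\int_{\partial\Delta}jg\,d\sigma-\frac12\int_\Delta\delta\Big)+o(m^4).
\end{equation*}
Lemma \ref{transform} gives $b_0=2\int_\Delta jg$. So we have an upper bound for $b_1$, and \eqref{DF} yields
\begin{equation*}
250\DF(\cG)=\frac35b_0-b_1\geq\cD_j(g)+\frac12\int_\Delta\delta\geq0.
\end{equation*}

For any linear function $\ell$, Lemmas \ref{EM} and \ref{polytope} give
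\begin{equation}\label{linear}
\sum_u2j\,\ell(m,u)=\Big(2\int_\Delta j\ell\Big)\Big(m^5+\frac35m^4\Big)+o(m^4).
\end{equation}
This proves the ``if'' part. Conversely, let $\DF(\cG)=0$. Then $\delta=0$ and $g$ is affine, so $m\Phi(u/m,l/m)$ is a linear function $\ell(m,u)$. Since $b_1=\frac35b_0$, the sum \eqref{linear} equals $w(m)+o(m^4)$. Lemma \ref{integral} shows that $\cG$ is almost linear.
\end{proof}

By \eqref{gr}, followed by the degree in $y$, every filtration of $R(e)$ specializes to a $\Z^3$-graded filtration of $R(0)$. Hence \emph{$(X_e,L)$ is K-semistable whenever $e$ has no zero.}

\subsection{Proof of the main theorem}

Choose a basis $h_1,h_2$ of $H^1(C,M^{-1})$. From now on we put
\begin{equation*}
e_1=h_1x^4,\qquad e_2=h_2y^4,\qquad e=(e_1,e_2),\qquad X=X_e,\qquad\cE=\cE_e.
\end{equation*}
The class $e$ has no zero, so $L$ is ample on $X$. The class $(e_1,0)$ has exactly one zero, and the class $0$ has infinitely many.

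We determine the automorphisms. There are no non-zero maps between $\cN$ and $\cO$ in either direction. So an endomorphism of $\cE$ is determined by a scalar on $\cN$ and a matrix on $\cO^{\oplus2}$ which are compatible with $e$. As $e_1$ and $e_2$ are linearly independent, $\cE$ is simple.

The connected linear group $\Aut^0(X,L)$ acts trivially on $C$ and on the Picard group of $X$. An element of it therefore induces $g\in\mathrm{PGL}_2$ with $g^*\cE\simeq\cE$, and $g$ determines the automorphism of $X$. Such a $g$ preserves the plane spanned by $h_1x^4$ and $h_2y^4$. This plane contains exactly two lines of decomposable tensors, so by connectedness $g$ is diagonal. Conversely, the changes of coordinates $z_k\mapsto z_k+e_kz_0$ are homogeneous if $y$ has weight $1$, $z_2$ has weight $4$, and the other variables have weight $0$. Thus $G=\Aut^0(X,L)$ is the torus generated by the scalars and by the $\C^*$ which acts on \eqref{monomial} with weight
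\begin{equation*}
\chi=i+4j_2.
\end{equation*}

\begin{proof}[Proof of Theorem A $(ii)$]
After a change of basis in $\cO^{\oplus2}$, the class of $\cE$ is $(e_1+e_2,e_2)$. Consider the family of classes
\begin{equation*}
(e_1+e_2,\ \tau e_2),\qquad\tau\in\C.
\end{equation*}
None of them has a zero, because $h_1x^4+h_2y^4$ vanishes nowhere on $\P^1$. By Lemma \ref{ample}, the corresponding family of projective bundles is relatively polarized. Scaling $z_2$ makes it a test configuration with smooth fibers. Its jumping numbers are the values of the linear function $-j_2$, so $\DF=0$ by \eqref{linear}.

The central fiber is the projectivization of a decomposable bundle. Every morphism $\P^2\to B$ is constant, so an isomorphism of the central fiber with $X$ would preserve the projections to $B$, up to an automorphism of $B$. Then $\cE$ would be decomposable, but it is simple.
\end{proof}

\begin{proof}[Proof of Theorem A $(i)$]
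We have seen that $(X,L)$ is K-semistable. Product configurations have $\DF=0$ by \eqref{linear}, since $G$ is the torus described above. Let $\cF$ be the filtration of a $G$-equivariant normal test configuration with $\DF=0$. It is graded by $\chi$.

Specialize $\cF$ by the degree $j_2$ to a filtration $\cF_1$ of $R(e_1,0)$. Then specialize $\cF_1$ by the degree $j_1$ to a filtration $\cF_0$ of $R(0)$. The filtration $\cF_0$ is graded by $\chi$, $j_1$ and $j_2$, hence by $\Z^3$. By Proposition \ref{bound} it is almost linear. After twisting the test configuration by a one-parameter subgroup of $G$ and a scalar character, we may assume that its linear function is
\begin{equation*}
\ell=\beta_1j_1+\beta_2j_2.
\end{equation*}
If $\ell=0$, the twisted configuration is trivial by \S\ref{filt}, and the original one is a product. So it suffices to show that $\beta_1=\beta_2=0$.

Finite generation of $\cF$ has the following consequence.
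\begin{itemize}
\item[$(*)$] For every $K\in\R$, the maximum of $\ell+K\chi$ on $\Delta$ is attained at a point with $j>0$.
\end{itemize}
Indeed, take finitely many generators $s_a\in R(e)_{m_a}$ of the Rees algebra, homogeneous for $\chi$. Let $\kappa$ be the maximum of $(\lambda(s_a)+K\chi(s_a))/m_a$. Then $\lambda(s)+K\chi(s)\leq\kappa m$ for all homogeneous $s\in R(e)_m$. Since $\cF_0$ is almost linear, there are jumping numbers equal to $\ell(u)$ with $u/m$ arbitrarily close to any given point of $\Delta$. So $\kappa\geq\max_\Delta(\ell+K\chi)$. On the other hand, the leading form of $s_a$ lies in some $R_{m_a,u_a}$, and $\lambda(s_a)\leq\ell(u_a)$. The maximum is thus attained at one of the points $u_a/m_a$. At these points $j>0$, by \eqref{RR}. This proves $(*)$.

Suppose that $\beta_1<0$. For $K\ll0$, the function $\ell+K\chi=\beta_1j_1+(\beta_2+4K)j_2+Ki$ is maximal only at the origin. This contradicts $(*)$.

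Suppose that $\beta_1>0$. The ring $R(e_1,0)$ and the filtration $\cF_1$ are graded by $j_2$, so we may twist $\cF_1$ by $-\beta_2j_2$. The result is opposite to the degree $\beta_1j_1$. By Lemma \ref{zeros}, the classes $(e_1,0)$ and $0$ have the same number of zeros, which is false. Hence $\beta_1=0$.

Suppose that $\beta_2<0$. On $\Delta$ we have $\ell+\chi\leq21-4j_1+\beta_2j_2$, so the maximum of $\ell+\chi$ is attained only at $(0,0,21)$. This contradicts $(*)$.

Suppose that $\beta_2>0$. Then $\cF$ is opposite to the degree $\beta_2j_2$. By Lemma \ref{zeros}, the classes $e$ and $(e_1,0)$ have the same number of zeros, which is false. Hence $\beta_2=0$.
\end{proof}

\subsection{Finite groups and real forms}

Let $\tau_1$ and $\tau_2$ be the translations of $C$ by two distinct points of order two. As $\deg M=2$, they lift to anticommuting involutions of $M$. We choose the basis of $H^1(C,M^{-1})$ so that $\tau_1$ fixes $h_1$ and changes the sign of $h_2$, while $\tau_2$ exchanges $h_1$ and $h_2$. The transformations
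\begin{align*}
\gamma_1&:\quad\tau_1,\quad(x,y)\mapsto(x,-y),\quad(z_1,z_2)\mapsto(z_1,-z_2),\\
\gamma_2&:\quad\tau_2,\quad(x,y)\mapsto(y,x),\quad(z_1,z_2)\mapsto(z_2,z_1)
\end{align*}
preserve $e$, and so define automorphisms of $X$. Since $\cE$ is simple, they are commuting involutions. They generate a group $\Gamma\simeq(\Z/2\Z)^2$ which acts freely, because it acts freely on $C$. They preserve the isomorphism class of $L$. Their lifts of order two commute up to sign, so $\Gamma$ acts on $L^{\otimes2}$.

We can arrange that all of this is defined over $\R$. Take $C=\{v^2=w^3-w\}$, let $M$ be given by twice the origin, and take $P$ real. Let $\tau_1,\tau_2$ be the translations by $(1,0)$ and $(-1,0)$. They act on the $w$-line with the real fixed points $1\pm\sqrt2$ and $-1\pm\sqrt2$. Hence their lifts of order two are real, and $h_1,h_2$ can be taken real. Let $\sigma_0$ be the resulting complex conjugation of $X$. Then $\sigma=\sigma_0\gamma_1\gamma_2$ is another antiholomorphic involution of $X$, and it lifts to an involution of $L^{\otimes2}$.

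Both $\Gamma$ and $\{1,\sigma\}$ preserve $E=C\times\P^1\times\P^1$ and its three projections. Neither group has a fixed point on either factor $\P^1$: indeed $\sigma$ acts on both as the antipodal map. Theorem B is contained in the next statement.

\begin{prop}\label{finite}
Let $\Gamma'$ be $\Gamma$ or $\{1,\sigma\}$. A normal test configuration of $(X,L)$ with $\DF=0$ whose filtration is $\Gamma'$-stable is trivial.
\end{prop}

\begin{proof}
Let $\cF$ be the filtration, and let $\cG$ be its specialization by the degree $j$. This is a $\Gamma'$-stable graded filtration of $R(0)=\bigoplus V_{m,j}$, where
\begin{equation*}
V_{m,j}=H^0\big(E,\ (M^j\otimes P^m)\boxtimes\cO(21m-4j)\boxtimes\cO(j)\big).
\end{equation*}
By Proposition \ref{bound}, the specialization of $\cG$ is almost linear for every monomial order on $\Z^3$. Proposition \ref{direction} gives a function
\begin{equation*}
\ell=\alpha m+k,\qquad k=\beta j+aj_2+bi,
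\end{equation*}
such that $\cG$ is opposite to the degree $k$, and such that $\ell$ is the function of any order refining $k$. Exchanging $z_1$ with $z_2$, and $x$ with $y$, if necessary, we may assume $a,b\geq0$.

We claim that $a=b=0$. Let $S=\bigoplus S_{m,j,k}$ be the subalgebra of Lemma \ref{opposite}, which is also graded by $j$. Let $\psi$ be the automorphism of $X_0=\P(\cN\oplus\cO^{\oplus2})$ given by Lemma \ref{zeros}. It covers an automorphism of $B$, and $\Aut(B)=\Aut(C)\times\mathrm{PGL}_2$. It also respects the decomposition $\cN\oplus\cO^{\oplus2}$, since there are no non-zero maps between the summands. So $\psi$ pulls back the divisors $\{z_2=0\}$ and $\{y=0\}$ to divisors $\{z'=0\}$ and $\{y'=0\}$, where $z'$ is a linear form in $z_1,z_2$ and $y'$ is a linear form in $x,y$.

Suppose that $a>0$. For $m\leq j\leq2m$ put
\begin{equation*}
k_0=\beta j+\tfrac12aj+b(21m-4j),\qquad U=\bigoplus_{k>k_0}S_{m,j,k},\qquad U^+=\sum_{k>k_0}\cG^{\alpha m+k}V_{m,j}.
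\end{equation*}
A monomial of degree $k>k_0$ has $j_2>j/2$. So for $s\in U$ the section $\iota(s)$ is divisible by $z_2^{\lfloor j/2\rfloor+1}$, and $s$ is divisible by $z'^{\lfloor j/2\rfloor+1}$.

We have $U\subseteq U^+$, and $U^+$ is $\Gamma'$-stable. Let $n_{m,j}$ be the total dimension of the summands $R_{m,u}\subseteq V_{m,j}$ with $k(u)>k_0$. It is at least $cm^3$ for a constant $c>0$. Since the jumping numbers are bounded by $\ell$, we have $\dim U^+\leq n_{m,j}$. Almost linearity gives $\sum_j(n_{m,j}-\dim U)=o(m^4)$. So for large $m$ there is a $j$ with $\dim U>\frac12\dim U^+$. Then $U\cap\gamma U\neq0$ for every $\gamma\in\Gamma'$.

Choose $\gamma$ which moves the point $\{z'=0\}$. We obtain a non-zero section, of degree $j$ in $(z_1,z_2)$, which is divisible by the $(\lfloor j/2\rfloor+1)$-th powers of two independent linear forms. This is absurd, so $a=0$. The same argument applies to $b$, with $y'$ and $21m-4j$ in place of $z'$ and $j$. This proves the claim.

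Now $\ell=\alpha m+\beta j$. If $\beta>0$, then $\cF$ is opposite to the degree $\beta j$ on $R(e)$. Lemma \ref{zeros} says that $e$ and $0$ have the same number of zeros, which is false.

If $\beta<0$, then \eqref{RR} gives $\lambda(s)<\alpha m$ for every non-zero $s\in R(e)_m$. By finite generation, $\lambda(s)\leq(\alpha-c)m$ for some $c>0$. This contradicts the existence of jumping numbers equal to $\alpha m+\beta j$ with $j/m$ arbitrarily small.

So $\beta=0$, and the test configuration is trivial by \S\ref{filt}.
\end{proof}

\begin{proof}[Proof of Corollary C]
For $(ii)$, take the real form of $(X,L^{\otimes2})$ defined by $\sigma$. A test configuration over $\R$ has a $\sigma$-stable filtration. So the assertion follows from Theorem A and Proposition \ref{finite}.

For $(i)$, let $(X',L')$ be the quotient of $(X,L^{\otimes2})$ by $\Gamma$. We show that it is K-stable. Let $(\cX',\cL')$ be a normal test configuration with $\DF\leq0$. The normalization $\cX$ of $\cX'$ in $X\times\C^*$, with the pulled-back polarization, is a $\Gamma$-equivariant normal test configuration for $X$.

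We use the non-Archimedean Mabuchi functional $M^{\NA}$ of \cite[\S7.3]{BHJ17}. It is given by the intersection formula for $\DF$, with $K_\cX$ replaced by $K_\cX+\cX_{0,\mathrm{red}}-\cX_0$. It satisfies $M^{\NA}\leq\DF$, with equality when the central fiber is reduced, and it is homogeneous under normalized base change. The map $\cX\to\cX'$ is \'etale away from the central fiber, so the above divisor is preserved by pull-back. Hence $M^{\NA}(\cX)=M^{\NA}(\cX')\leq0$.

A suitable normalized base change of $\cX$ has reduced central fiber, and therefore has $\DF\leq0$. It is trivial by Theorem B. Its quotient by $\Gamma$ is the normalized base change of $\cX'$. Base change only rescales the limit distribution of the jumping numbers, so $\cX'$ is trivial.
\end{proof}

\section{Characterization of product test configurations on toric varieties}

In this section we prove Theorem D. A rational piecewise linear concave function $g$ on $Q$ defines, after scaling, a $T$-equivariant normal test configuration with $\DF=\cD(g)/\vol(Q)$. It is a product exactly when $g$ is affine \cite{Don02}. So $(i)\Rightarrow(ii)\Rightarrow(iii)$.

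Assume $(iii)$. By uniform approximation, $\cD(g)\geq0$ for every continuous concave $g$. The following lemma is proved by a radial truncation, in the spirit of \cite[\S5]{Don02}.

\begin{lem}\label{Lipschitz}
A continuous concave function $g$ on $Q$ with $\cD(g)=0$ is Lipschitz.
\end{lem}

\begin{proof}
Put $f=-g$ and take an interior point of $Q$ as the origin. For large $K$, let $f_K$ be the supremum of the affine functions which lie below $f$ on $Q$ and are at least $-K$ at the origin. It is convex and Lipschitz. We show that $h=f-f_K\geq0$ vanishes.

Fix $z\in\partial Q$ and let $0<t<1$. The function $(f_K(tz)+K)/t$ is non-increasing in $t$. If $h(tz)>0$, every supporting affine function of $f$ at $tz$ is less than $-K$ at the origin. This has two consequences. First, $(f(tz)+K)/t$ is increasing there. Hence $h(tz)/t$ is non-decreasing on $(0,1]$, and $h(tz)\leq h(z)$. Secondly,
\begin{equation*}
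f(z)\geq f(tz)+\frac{1-t}t\big(f(tz)+K\big),
\end{equation*}
so that $1-t\leq C/K$. Together these give $\int_Qh\leq(C'/K)\int_{\partial Q}h\,d\sigma$, with $C'$ independent of $K$. Therefore
\begin{equation*}
0\leq\cD(-f_K)=\bar S\int_Qh-\int_{\partial Q}h\,d\sigma\leq-\Big(1-\frac{C'\bar S}K\Big)\int_{\partial Q}h\,d\sigma.
\end{equation*}
For large $K$ the function $h$ vanishes on $\partial Q$, and hence on $Q$.
\end{proof}

Let $(\cX,\cL)$ be any normal test configuration, with filtration $\cF$, and put $n=\dim X$. Choose a monomial order on $\Z^n$. The weight spaces $R_{m,u}$ are one-dimensional, so the specialization of $\cF$ is a superadditive function $J(m,u)$. Let $g$ be its concave transform. By Lemmas \ref{transform} and \ref{EM} we have $b_0=\int_Qg$ and
\begin{equation}\label{toric}
w(m)\leq\sum_umg(u/m)\leq m^{n+1}\int_Qg+\frac{m^n}2\int_{\partial Q}g\,d\sigma+o(m^n).
\end{equation}
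It follows that $\DF(\cX,\cL)\geq\cD(g)/\vol(Q)\geq0$.

Suppose that $\DF(\cX,\cL)=0$. Then $\cD(g)=0$, and both inequalities in \eqref{toric} are equalities up to $o(m^n)$. By Lemmas \ref{Lipschitz} and \ref{integral}, the function $g$ is rational piecewise linear. By $(iii)$ it is affine. So the specialization is almost linear, and this holds for every monomial order.

Proposition \ref{direction} now gives $\ell=\alpha m+\inn{\beta,u}$ such that $\cF$ is opposite to the degree $k=\inn{\beta,u}$. Let $S=\bigoplus S_{m,k}$ and $\iota\colon S\to R$ be as in Lemma \ref{opposite}. Let $(\cX',\cL')$ be the product configuration whose weights are given by $\ell$.

Add the same large multiple of the central fiber to $\cL$ and to $\cL'$. Then all weights are positive, and the compactifications $(\bar\cX,\bar\cL)$ and $(\bar\cX',\bar\cL')$ over $\P^1$ are ample. We have
\begin{equation*}
H^0(\bar\cX,m\bar\cL)=\bigoplus_{\lambda\geq0}\tau^{-\lambda}\cF^\lambda R_m,
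\end{equation*}
and similarly for $\bar\cX'$. The spaces
\begin{equation*}
\tilde S_m=\bigoplus_k\ \bigoplus_{0\leq\lambda\leq\alpha m+k}\tau^{-\lambda}S_{m,k}
\end{equation*}
form a subalgebra of the section ring of $\bar\cX$, and $\iota$ embeds it in the section ring of $\bar\cX'$. The three graded rings all have dimension $w(m)+o(m^{n+1})$ in degree $m$.

By Proposition \ref{full}, $\iota$ induces an isomorphism $\bar\cX\simeq\bar\cX'$ which identifies the polarizations. It preserves the function $\tau$ and the grading by $\lambda$, so it is an isomorphism of $\C^*$-equivariant families. Hence $(\cX,\cL)$ is a product. Conversely, the filtration of a product configuration has the jumping numbers of a linear function, because every one-parameter subgroup of $\Aut(X,L)$ is conjugate into the maximal torus. So it has $\DF=0$ by $(iii)$. This proves $(i)$.
\qed

\begin{thebibliography}{ACGT08}

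\bibitem[ACGT08]{ACGT08} V.~Apostolov, D.~M.~J. Calderbank, P.~Gauduchon, and C.~W. T{\o}nnesen-Friedman:
\emph{Hamiltonian 2-forms in K\"ahler geometry, III. Extremal metrics and stability}.
Invent. Math. \textbf{173} (2008), 547--601.

\bibitem[BDL20]{BDL20} R.~J. Berman, T.~Darvas, and C.~H. Lu:
\emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}.
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020), 267--289.

\bibitem[BC11]{BC11} S.~Boucksom and H.~Chen:
\emph{Okounkov bodies of filtered linear series}.
Compos. Math. \textbf{147} (2011), 1205--1229.

\bibitem[BHJ17]{BHJ17} S.~Boucksom, T.~Hisamoto, and M.~Jonsson:
\emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}.
Ann. Inst. Fourier \textbf{67} (2017), 743--841.

\bibitem[CS19]{CS19} G.~Codogni and J.~Stoppa:
\emph{Torus equivariant K-stability}.
Moduli of K-stable varieties, Springer INdAM Ser. \textbf{31} (2019), 15--35. \texttt{arXiv:1602.03451}.

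\bibitem[DSz16]{DSz16} V.~Datar and G.~Sz\'ekelyhidi:
\emph{K\"ahler--Einstein metrics along the smooth continuity method}.
Geom. Funct. Anal. \textbf{26} (2016), 975--1010.

\bibitem[Don02]{Don02} S.~K. Donaldson:
\emph{Scalar curvature and stability of toric varieties}.
J. Differential Geom. \textbf{62} (2002), 289--349.

\bibitem[FKL16]{FKL16} M.~Fulger, J.~Koll\'ar, and B.~Lehmann:
\emph{Volume and Hilbert function of $\R$-divisors}.
Michigan Math. J. \textbf{65} (2016), 371--387.

\bibitem[GKR68]{GKR68} D.~Gale, V.~Klee, and R.~T. Rockafellar:
\emph{Convex functions on convex polytopes}.
Proc. Amer. Math. Soc. \textbf{19} (1968), 867--873.

\bibitem[His16]{His16} T.~Hisamoto:
\emph{Orthogonal projection of a test configuration to vector fields}.
Preprint, 2016.

\bibitem[Li22]{Li22} C.~Li:
\emph{Geodesic rays and stability in the cscK problem}.
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022), 1529--1574.

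\bibitem[LWX21]{LWX21} C.~Li, X.~Wang, and C.~Xu:
\emph{Algebraicity of the metric tangent cones and equivariant K-stability}.
J. Amer. Math. Soc. \textbf{34} (2021), 1175--1214.

\bibitem[Liu26]{Liu26} J.~Liu:
\emph{Disproof of the Yau--Tian--Donaldson conjecture}.
\texttt{arXiv:2608.19301}.

\bibitem[LZ22]{LZ22} Y.~Liu and Z.~Zhu:
\emph{Equivariant K-stability under finite group action}.
Internat. J. Math. \textbf{33} (2022), 2250007.

\bibitem[Sz\'e07]{Sze07} G.~Sz\'ekelyhidi:
\emph{Extremal metrics and K-stability}.
Bull. Lond. Math. Soc. \textbf{39} (2007), 76--84.

\bibitem[Sz\'e15]{Sze15} G.~Sz\'ekelyhidi:
\emph{Filtrations and test-configurations}. With an appendix by S.~Boucksom.
Math. Ann. \textbf{362} (2015), 451--484.

\bibitem[Tat11]{Tat11} T.~Tate:
\emph{Asymptotic Euler--Maclaurin formula over lattice polytopes}.
J. Funct. Anal. \textbf{260} (2011), 501--540.

\bibitem[Tru26]{Tru26} A.~Trusiani:
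\emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}. With an appendix by S.~Boucksom.
\texttt{arXiv:2605.30063}.

\bibitem[WN12]{WN12} D.~Witt Nystr\"om:
\emph{Test configurations and Okounkov bodies}.
Compos. Math. \textbf{148} (2012), 1736--1756.

\bibitem[Zar62]{Zar62} O.~Zariski:
\emph{The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface}.
Ann. of Math. (2) \textbf{76} (1962), 560--615.

\bibitem[Zhu21]{Zhu21} Z.~Zhuang:
\emph{Equivariant K-stability and optimal destabilization}.
Invent. Math. \textbf{226} (2021), 195--223.

\end{thebibliography}
\end{document}
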